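\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\om}{\omega}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\QED}{\hfill {\bf QED}\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{nta}[theorem]{Notation}
\numberwithin{equation}{section}

\title{\bf Rotation vectors of commuting surface homeomorphisms and a
Milnor--Wood inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\Sigma$ be a closed oriented surface of genus at least two.
We prove that two commuting homeomorphisms of $\Sigma$ isotopic to the
identity have, for every common invariant probability measure, rotation
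vectors with intersection number zero. For the area measure this settles the
$C^0$ version of the theorem of Kawasaki, Kimura, Matsushita and Mimura on
fluxes of commuting symplectomorphisms. For that measure we also prove a
Milnor--Wood inequality for actions of surface groups. It shows that the
intersection form defines a bounded class on the group of area-preserving
homeomorphisms isotopic to the identity.

\smallskip
\noindent {\bf AMS classification (2020)}: 37E30, 37E45, 53D22, 57S05
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface and let $\Homeo_0(\Sigma)$ be the
group of its homeomorphisms isotopic to the identity. If
$f\in\Homeo_0(\Sigma)$ preserves a Borel probability measure $\mu$, then the
mean homological displacement of points along an isotopy is a class
$\rho_\mu(f)\in H_1(\Sigma,\R)$, called the rotation vector. When $\mu$ is
given by an area form, $\rho_\mu$ is the mass flow homomorphism of Fathi
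\cite{Fa}, and on diffeomorphisms it is Poincar\'e dual to the flux. It maps
onto $H_1(\Sigma,\R)$. We are interested in the restrictions which a relation
between homeomorphisms puts on their rotation vectors. The first relation to
consider is $fg=gf$.

On the sphere there is nothing to ask, and on the torus any two classes are
realized by translations. In higher genus there is an obstruction. Kawasaki,
Kimura, Matsushita and Mimura \cite{KKMM} proved that the fluxes of two
commuting symplectomorphisms isotopic to the identity have cup product zero,
and they raised the question whether the same holds for area-preserving
homeomorphisms. Their proof rests on the Calabi quasimorphism of Py \cite{Py},
which is not continuous in the $C^0$ topology (see \cite{EPP}). So one cannot
simply pass to a limit. Smooth approximations of commuting homeomorphisms
have a commutator which is $C^0$ small, but its Calabi invariant may be large.

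We answer this question affirmatively, and the answer does not depend on the
area form. If $f,g\in\Homeo_0(\Sigma)$ commute and $\mu,\nu$ are any two
common invariant probability measures, then
$$\rho_\mu(f)\cdot\rho_\nu(g)=\rho_\mu(g)\cdot\rho_\nu(f),$$
where the dot is the intersection form (Theorem \ref{comm}). For $\mu=\nu$ this says that $\rho_\mu(f)\cdot\rho_\mu(g)=0$.

The proof has three ingredients. First, a typical orbit of the group
generated by $f$ and $g$ follows a single geodesic of the hyperbolic plane,
with speed given by a linear form on $\Z^2$. For one homeomorphism such
tracking geodesics are known from Lessa \cite{Le} and from Garc\'{\i}a-Sassi,
Guih\'eneuf and Lessa \cite{GGL}, and they go back to \cite{KaM}. Secondly,
homology classes with nonzero intersection number can only come from
geodesics which cross. Finally, if two tracking geodesics cross and the two
linear forms are independent, then the two orbits wind around each other
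along the boundary of a large square in $\Z^2$. This contradicts
commutativity. Winding numbers of pairs of orbits are a classical tool, see
\cite{Ha,GG}. Their usual drawback is that they need not be integrable for a
homeomorphism. We use them for one pair of orbits at a time and never
integrate them.

Next we treat longer relations. Let $\Sigma$ have genus $p\geq 2$ and area
one. We show that area-preserving $f_i,g_i\in\Homeo_0(\Sigma)$ with
$[f_1,g_1]\cdots[f_h,g_h]=\mathrm{id}$ satisfy
$$\Big|\sum_{i=1}^h\rho(f_i)\cdot\rho(g_i)\Big|\leq\frac{h-1}{p-1}$$
(Theorem \ref{MW}). The case $h=1$ gives a second, independent answer to the
question above. For diffeomorphisms the inequality comes from two known
facts. The transverse symplectic form of a flat bundle has square zero, as in
the work of Kotschick and Morita \cite{KM1,KM2}, and hyperbolic triangles have
bounded area. We claim no novelty in that case. For homeomorphisms we show
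that the Calabi invariant of the error made in smoothing the relation is
exactly zero. Here we rely on the theorem of Cristofaro-Gardiner,
Humili\`ere, Mak, Seyfaddini and Smith \cite{CHMSS} that the Calabi
homomorphism of the disc extends to homeomorphisms.

The last section contains consequences and examples. In particular the mass
flow homomorphism does not split, and the intersection form pulls back to a
nonzero bounded class.

Two questions are left open. We do not know the best constant in the
inequality. We also do not know whether it holds for $h\geq2$ when the measure
has atoms or does not have full support.

\section{Rotation vectors of commuting homeomorphisms}

From now on $\Sigma=\Hy/\Gamma$ is a closed oriented hyperbolic surface of
genus $p\geq2$, where $\Hy$ is the Poincar\'e disc with distance $d$. Every
$f\in\Homeo_0(\Sigma)$ has a lift $\tilde f$ commuting with $\Gamma$. It is
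unique because $\Gamma$ has trivial center, so $f\mapsto\tilde f$ is a
homomorphism. The number
$$\|f\|=\sup_{z\in\Hy}d(z,\tilde fz)$$
is finite, and near the identity it is the usual $C^0$ distance to the
identity.

For a closed 1--form $\alpha$ on $\Sigma$ let $u_\alpha$ be a primitive of its
lift to $\Hy$. This is a Lipschitz function. If $\tilde x$ is a lift of $x$,
then $u_\alpha(\tilde f\tilde x)-u_\alpha(\tilde x)$ depends only on $x$. The
{\bf rotation vector} is defined by
$$\langle[\alpha],\rho_\mu(f)\rangle=
\int_\Sigma\big(u_\alpha(\tilde f\tilde x)-u_\alpha(\tilde x)\big)\,d\mu(x).$$
It is a continuous homomorphism on the subgroup preserving $\mu$.

\begin{nta} In this section $f,g\in\Homeo_0(\Sigma)$ commute. For
$q=(m,n)\in\Z^2$ we write $T^q=f^mg^n$ and $\tilde T^q=\tilde f^m\tilde g^n$.
The standard basis of $\Z^2$ is $e_1,e_2$. Invariant means invariant under
both $f$ and $g$.
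\end{nta}

The first lemma is the easy, bounded case of the ergodic theorem of \cite{BD}.

\begin{lemma}\label{coc} Let $\mu$ be an invariant probability measure and $S$
an invariant Borel set. Let $c(q,\cdot)$, $q\in\Z^2$, be bounded Borel
functions on $S$ such that
$$c(q+q',x)=c(q,T^{q'}x)+c(q',x).$$
Then for almost every $x\in S$ there is a linear form $l_x$ on $\R^2$ with
$$c(q,x)=l_x(q)+o(|q|)\qquad\text{as }|q|\to\infty.$$
The function $x\mapsto l_x(q)$ is invariant and has the same integral over $S$
as $c(q,\cdot)$. If $c(q,x)=\delta(T^qx)-\delta(x)$ for a finite Borel function
$\delta$, then $l_x=0$ almost everywhere.
\end{lemma}

{\bf Proof}. By the Birkhoff theorem $l_x(q)=\lim c(nq,x)/n$ exists almost
everywhere and is the conditional expectation of $c(q,\cdot)$ with respect to
the $T^q$--invariant sets. Since
$$|c(nq,T^{q'}x)-c(nq,x)|\leq2\sup|c(q',\cdot)|,$$
the limit is invariant under all of $\Z^2$. Hence it is also the conditional
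expectation with respect to the $\Z^2$--invariant sets, and the cocycle
identity shows that it is additive in $q$.

The function $q\mapsto c(q,x)$ is Lipschitz. For every $\eta>0$ there is a
finite set $Q\subset\Z^2$ such that each large $q$ lies within $\eta|q|$ of a
positive multiple of an element of $Q$. So convergence along rays gives the
uniform estimate. In the last case the Poincar\'e recurrence theorem shows
that $\delta(T^{nq}x)$ is bounded along a subsequence, and so $l_x(q)=0$. \QED

Apply the lemma to $u_\alpha(\tilde T^q\tilde x)-u_\alpha(\tilde x)$, with
$[\alpha]$ running over a basis of $H^1(\Sigma,\R)$. For almost every $x$ we
get a homomorphism $\rho_x:\Z^2\to H_1(\Sigma,\R)$ such that
\begin{equation}\label{point}
u_\alpha(\tilde T^q\tilde x)=\langle[\alpha],\rho_x(q)\rangle+o(|q|),\qquad
\int_\Sigma\rho_x(q)\,d\mu(x)=\rho_\mu(T^q).
\end{equation}
All geodesics below have unit speed. We say that a geodesic $\gamma$ of $\Hy$
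has {\bf asymptotic class} $v\in H_1(\Sigma,\R)$ if
$u_\alpha(\gamma(t))=t\langle[\alpha],v\rangle+o(|t|)$ as $t\to\pm\infty$, for
every $\alpha$.

\begin{prop}\label{track} For $\mu$--almost every $x$ with $\rho_x\neq0$, and
every lift $\tilde x$, there are a geodesic $\gamma$ with an asymptotic class
$v$ and a nonzero linear form $l$ such that
\begin{equation}\label{tr}
d\big(\tilde T^q\tilde x,\gamma(l(q))\big)=o(|q|),\qquad\rho_x(q)=l(q)\,v.
\end{equation}
\end{prop}

{\bf Proof}. It is enough to work on the invariant set where $\rho_x(e)\neq0$,
for $e=e_1$ and for $e=e_2$. Put $z_n=\tilde T^{ne}\tilde x$. By the
subadditive ergodic theorem the limits
$a_\pm=\lim_{n\to+\infty}d(\tilde x,z_{\pm n})/n$ exist almost everywhere. They
are positive by (\ref{point}), because $u_\alpha$ is Lipschitz. So
$1-|z_n|^2=\exp(-a_+n+o(n))$ as $n\to+\infty$. The distances $d(z_n,z_{n+1})$
are bounded, hence $|z_{n+1}-z_n|=O(1-|z_n|^2)$. It follows that $z_n$
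converges to a point $\xi_+$ of the unit circle and that
$|z_n-\xi_+|\leq\exp(-a_+n+o(n))$. In terms of the Busemann function
$B_\xi(z)=\log\big(|z-\xi|^2/(1-|z|^2)\big)$ we get
\begin{equation}\label{bus}
B_{\xi_\pm}(z_{\pm n})\leq-a_\pm n+o(n),
\end{equation}
where $\xi_-$ is obtained in the same way from $z_{-n}$.

If $\tilde x$ is replaced by $\tilde T^q\tilde x$, then $z_n$ is replaced by
$\tilde T^qz_n$, which is at distance at most $\|T^q\|$ from $z_n$. So $\xi_\pm$
do not change along the orbit. They also depend $\Gamma$--equivariantly on
$\tilde x$. Therefore
$B_{\xi_+}(\tilde T^q\tilde x)-B_{\xi_+}(\tilde x)$ is a cocycle as in Lemma
\ref{coc}. By (\ref{bus}) its linear form is negative on $e$. If
$\xi_-=\xi_+$, it is negative on $-e$ as well, which is absurd. Thus
$\xi_-\neq\xi_+$ almost everywhere.

Let $\gamma$ be the geodesic from $\xi_-$ to $\xi_+$. For $z\in\Hy$ let
$\gamma(s(z))$ be the orthogonal projection of $z$ to $\gamma$. Both $s$ and
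the distance to $\gamma$ are 1--Lipschitz. So Lemma \ref{coc} applies to
$$s(\tilde T^q\tilde x)-s(\tilde x)\qquad\text{and}\qquad
d(\tilde T^q\tilde x,\gamma)-d(\tilde x,\gamma).$$
The first cocycle gives a linear form $l$. The second one is the coboundary of
the function $x\mapsto d(\tilde x,\gamma)$, so it is $o(|q|)$. This proves the
first part of (\ref{tr}), and $l(e)\neq0$ because $a_+>0$. Now (\ref{point})
gives
$$u_\alpha(\gamma(l(q)))=\langle[\alpha],\rho_x(q)\rangle+o(|q|).$$
Taking $q=ne$ with $n\to\pm\infty$, we see that $\gamma$ has asymptotic class
$v=\rho_x(e)/l(e)$. Taking multiples of an arbitrary $q$, we get
$\rho_x(q)=l(q)v$. \QED

Two geodesics of $\Hy$ {\bf cross} if they have exactly one common point.

\begin{lemma}\label{cross} Let $\gamma,\gamma'$ have asymptotic classes $v,v'$.
If $v\cdot v'\neq0$, then $\gamma$ crosses a $\Gamma$--translate of $\gamma'$.
\end{lemma}

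{\bf Proof}. If a translate of $\gamma'$ has the same image as $\gamma$, then
$v'=\pm v$ and $v\cdot v'=0$. So if the conclusion fails, the projections of
$\gamma$ and $\gamma'$ to $\Sigma$ are disjoint. Close up the projections of
$\gamma([0,t])$ and $\gamma'([0,t])$ by shortest geodesics. The two loops have
classes $tv+o(t)$ and $tv'+o(t)$, so their intersection number is
$t^2\,v\cdot v'+o(t^2)$.

Cut both loops into $O(t)$ geodesic arcs much shorter than the injectivity
radius, with $O(1)$ arcs in the closing parts. After a small generic
perturbation of the end points, disjoint arcs remain disjoint and any two arcs
meet at most once. Each intersection involves an arc of a closing part. So the
intersection number is $O(t)$, and $v\cdot v'=0$. \QED

Let $\mathcal C$ be the space of ordered pairs of distinct points of $\Hy$, and
let $\mathcal C_R$ consist of the pairs at distance greater than $R$. The
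inclusion $\mathcal C_R\subset\mathcal C$ is a homotopy equivalence, and so is
the map
$$\theta:\mathcal C\to\R/2\pi\Z,\qquad\theta(z,w)=\arg(w-z).$$
Let $\phi\in\Homeo_0(\Sigma)$ and $(z,w)\in\mathcal C_{2\|\phi\|}$. Move $z$ to
$\tilde\phi z$ and $w$ to $\tilde\phi w$ along geodesic segments. The two
points do not collide. Denote by $W_\phi(z,w)\in\R$ the variation of $\theta$
during this motion. This is a continuous real lift of
$\theta(\tilde\phi z,\tilde\phi w)-\theta(z,w)$ over $\mathcal C_{2\|\phi\|}$,
so it extends uniquely to a continuous lift over all of $\mathcal C$. We have
\begin{equation}\label{wind}
W_{\phi\psi}(z,w)=W_\phi(\tilde\psi z,\tilde\psi w)+W_\psi(z,w).
\end{equation}
Indeed, the difference of the two sides is continuous with values in
$2\pi\Z$. It vanishes when $z$ and $w$ are far apart, since both motions then
take place in two disjoint balls.

The next lemma is the main step.

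\begin{lemma}\label{key} Suppose that $z,w\in\Hy$ satisfy
$$d\big(\tilde T^qz,\gamma(l(q))\big)=o(|q|),\qquad
d\big(\tilde T^qw,\gamma'(l'(q))\big)=o(|q|),$$
where the geodesics $\gamma$ and $\gamma'$ cross. Then the linear forms $l$ and
$l'$ are linearly dependent.
\end{lemma}

{\bf Proof}. Assume that they are independent. We can shift the parameters and
choose the disc model so that $\gamma(0)=\gamma'(0)=0$. Then
$\gamma(s)=\tanh(s/2)\zeta$ and $\gamma'(s)=\tanh(s/2)\zeta'$, where
$\zeta,\zeta'$ are linearly independent unit vectors. There is a constant $b$
with $d(\gamma(s),\gamma'(s'))\geq\max(|s|,|s'|)-b$ for all $s,s'$.

Let $q$ run once around the boundary of the square $[-N,N]^2\subset\R^2$. Then
$$\Lambda_0(q)=\big(\gamma(l(q)),\gamma'(l'(q))\big)$$
is a loop in $\mathcal C_{\kappa N}$, for some $\kappa>0$ and all large $N$. The
map
$$q\mapsto\tanh(l'(q)/2)\,\zeta'-\tanh(l(q)/2)\,\zeta$$
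is an embedding of $\R^2$ in the plane which fixes the origin. So $\theta$ has
degree $\pm1$ on $\Lambda_0$.

Define a second loop by $\Lambda(q)=(\tilde T^qz,\tilde T^qw)$ at the lattice
points of the boundary, joining consecutive values by geodesic segments in each
coordinate. Each coordinate of $\Lambda$ is within $o(N)$ of the corresponding
coordinate of $\Lambda_0$. For large $N$, geodesic interpolation is therefore a
homotopy between the two loops in $\mathcal C_{\kappa N/2}$. So $\theta$ has
degree $\pm1$ on $\Lambda$.

On the other hand, once $\kappa N/2>2\max(\|f\|,\|g\|)$, the variation of
$\theta$ along each step of $\Lambda$ is the value of $W_\phi$ at the initial
point of the step, where $\phi$ is one of $f^{\pm1},g^{\pm1}$. The composition
of all the steps is the identity, because $f$ and $g$ commute. By (\ref{wind})
the total variation is $W_{\mathrm{id}}=0$. This is a contradiction. \QED

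\begin{theorem}\label{comm} Let $\Sigma$ be a closed oriented surface of genus
at least two and let $f,g\in\Homeo_0(\Sigma)$ commute. If $\mu$ and $\nu$ are
Borel probability measures invariant under $f$ and $g$, then
$$\rho_\mu(f)\cdot\rho_\nu(g)=\rho_\mu(g)\cdot\rho_\nu(f).$$
In particular $\rho_\mu(f)\cdot\rho_\mu(g)=0$.
\end{theorem}

{\bf Proof}. By (\ref{point}) it suffices to show that
$$I(x,y)=\rho_x(e_1)\cdot\rho_y(e_2)-\rho_x(e_2)\cdot\rho_y(e_1)$$
vanishes for $\mu\times\nu$--almost every $(x,y)$. This is clear if $\rho_x=0$
or $\rho_y=0$. Otherwise let $(\gamma,l,v)$ and $(\gamma',l',v')$ be given by
Proposition \ref{track} for lifts $\tilde x$ and $\tilde y$. Then
$$I(x,y)=\big(l(e_1)l'(e_2)-l(e_2)l'(e_1)\big)\;v\cdot v'.$$
Suppose $v\cdot v'\neq0$. By Lemma \ref{cross} we can translate $\tilde y$ and
$\gamma'$ by an element of $\Gamma$ so that $\gamma$ and $\gamma'$ cross. By
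Lemma \ref{key} the first factor is then zero. The last assertion follows by
taking $\nu=\mu$, since the intersection form is skew. \QED

\section{Area-preserving homeomorphisms and the Calabi invariant}

Let $\om$ be the hyperbolic area form, scaled so that $\int_\Sigma\om=1$. A
geodesic triangle then has area at most $\frac1{4(p-1)}$. In this section all
homeomorphisms preserve orientation and area. We write $\mathcal G$ for the
group of those in $\Homeo_0(\Sigma)$, and $\rho$ for $\rho_\om$. Hamiltonians
are not normalized, and their vector fields are given by $\iota_{X_t}\om=dH_t$.

Let $U$ be the interior of a compact surface with nonempty boundary. The mass
flow of a compactly supported isotopy of $U$ is defined as before, with values
in $H_1(U,\R)$. A homeomorphism supported in a disc is isotopic to the identity
with zero mass flow. A diffeomorphism of $U$ which is isotopic to the identity
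with compact support and zero mass flow is the time one map of a compactly
supported Hamiltonian $H$. Its Calabi invariant is
$\Cal=\int_0^1\!\int_UH_t\,\om\,dt$.

We use the following results.

\begin{itemize}
\item[(A)] {\it Smoothing} \cite{Oh,Si}. A homeomorphism of a compact surface
which is the identity near the boundary is a uniform limit of area-preserving
diffeomorphisms which are the identity near the boundary.

\item[(B)] {\it Fragmentation} \cite{Fa}, see also \cite{Se}. Given a finite
cover of $\Sigma$ by open discs, there is $m$ such that every
$\varepsilon\in\ker\rho$ close to the identity is a product of $m$
homeomorphisms, each compactly supported in one of the discs. The factors can be
chosen to tend to the identity as $\varepsilon$ does. Also, a homeomorphism of
an open annulus which is isotopic to the identity with compact support and zero
mass flow is a product of homeomorphisms supported in discs.

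\item[(C)] {\it Extension of the Calabi invariant} \cite{CHMSS}. For an open
disc $\mathbb D$ of finite area, $\Cal$ extends to a real valued homomorphism
on the group of all compactly supported area-preserving homeomorphisms of
$\mathbb D$.
\end{itemize}

\begin{nta} Fix a disc $\mathbb D$ of area $2$ and an extension
$\overline{\Cal}$ as in (C). A {\bf piece} is a pair $(u,\Delta)$, where
$\Delta\subset\Sigma$ is a closed topological disc and $u\in\mathcal G$ is
supported in the interior of $\Delta$. We put
$C(u,\Delta)=\overline{\Cal}(\iota u\iota^{-1})$, where
$\iota:\Delta\to\mathbb D$ is an embedding preserving orientation and area.
\end{nta}

\begin{lemma}\label{piece} The number $C(u,\Delta)$ does not depend on $\iota$.
Moreover $C(u^{-1},\Delta)=-C(u,\Delta)$, and
$C(wuw^{-1},w\Delta)=C(u,\Delta)$ for every $w\in\mathcal G$.
\end{lemma}

{\bf Proof}. By the Schoenflies theorem two such embeddings differ by a
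compactly supported homeomorphism of $\mathbb D$, not necessarily
area-preserving. The complements of their images have equal areas. So by the
Oxtoby--Ulam theorem \cite{OU} this homeomorphism can be made area-preserving
without changing it on the image of $\Delta$. A homomorphism to $\R$ is
invariant under conjugation, which gives the first claim. The second is clear.
For the third, use the embedding $\iota w^{-1}$ of $w\Delta$. \QED

Let $H$ be a Hamiltonian on $\Sigma$ with time one map $R$. Follow the lifted
trajectory from $\tilde x$ to $\tilde R\tilde x$ and return along the geodesic.
Denote by $e_H(x)$ the signed area enclosed by this loop, and put
$$E(H)=\int_\Sigma e_H\,\om,\qquad M(H)=\int_0^1\!\!\int_\Sigma H_t\,\om\,dt.$$

Choose a union $c$ of $p$ disjoint simple closed geodesics such that
$P=\Sigma\setminus c$ is connected and planar. Choose $r>0$ so small that the
closed $r$--neighborhood of $c$ is a union of $p$ disjoint annuli, and let $N$
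be its interior.

\begin{lemma}\label{local} There is a constant $K$, depending only on $\Sigma$,
$c$ and $r$, with the following property. Let
$(u_1,\Delta_1),\dots,(u_n,\Delta_n)$ be pieces such that
$$\operatorname{diam}\Delta_j\leq r/4,\qquad\sum_j\|u_j\|<r/4,\qquad
\sum_jC(u_j,\Delta_j)=0.$$
If $R=u_1\cdots u_n$ is a diffeomorphism, then it is the time one map of a
Hamiltonian $H$ with $M(H)=0$ and $|E(H)|\leq K$.
\end{lemma}

{\bf Proof}. The surfaces $N$ and $P$ are planar and have area at most one. So
they have smooth embeddings in $\mathbb D$ preserving orientation and area.
Pulling back $\overline{\Cal}$, we get homomorphisms $C_N$ and $C_P$ on the
groups of compactly supported homeomorphisms of $N$ and of $P$. They extend the
Calabi invariants. By Lemma \ref{piece}, each of them takes the value
$C(u,\Delta)$ on a piece whose disc lies in the surface in question.

Call a piece near if its disc is at distance less than $r/2$ from $c$, and far
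otherwise. Move all near factors of $R$ to the left. Each of them gets
conjugated by a product of far factors, which moves points by less than $r/4$.
So its new disc lies in $N$. We obtain $R=U_NU_P$, where $U_N$ is a product of
pieces in $N$, and $U_P$ is the product of the far pieces. By Lemma
\ref{piece},
\begin{equation}\label{zero}
C_N(U_N)+C_P(U_P)=0.
\end{equation}
Also $\|U_P\|<r/4$ and $\|U_N\|<r/2$.

We now make the two factors smooth. Near $c$ the map $U_N$ coincides with $R$.
Hence in each annulus of $N$ the image of the core under $R$ is a smooth
essential circle, which cuts the annulus into parts of the same areas as the
core does. By isotopy extension and Moser's argument there is an
area-preserving diffeomorphism $R_0$, compactly supported in $N$, which equals
$R$ near $c$. Then $V_0=R_0^{-1}U_N$ is compactly supported in
$N\cap P$, a union of $2p$ annuli. By (A) there is a diffeomorphism $V_1$,
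compactly supported in $N\cap P$, such that $V=V_1^{-1}V_0$ is as close to the
identity as we wish. In each annulus $V$ is then isotopic to the identity with
compact support and has small mass flow. Changing $V_1$ by small twist maps, we
arrange that these mass flows vanish and that $\|V\|\leq r$. By (B), $V$ is a
product of pieces in $N\cap P$. Therefore
\begin{equation}\label{same}
C_N(V)=C_P(V).
\end{equation}

Put
$$R_N=U_NV^{-1}=R_0V_1,\qquad R_P=VU_P=R_N^{-1}R.$$
These are diffeomorphisms with $R=R_NR_P$ and $\|R_N\|,\|R_P\|\leq2r$. They are
products of pieces in $N$ and in $P$ respectively. So they are generated by
Hamiltonians $H_N$ and $H_P$ compactly supported in $N$ and in $P$. Let $H$ be
$H_P$ followed by $H_N$. By (\ref{zero}) and (\ref{same}),
$$M(H)=C_N(R_N)+C_P(R_P)=0.$$

It remains to estimate $E(H)$. Let $U$ be $N$ or $P$, and fix a bounded
primitive $\lambda$ of $\om$ on $U$. The components of the preimage of $U$ in
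$\Hy$ are convex. So for $x\in U$ the loop defining $e_{H_U}(x)$ stays in one of
them, and $e_{H_U}(x)$ is the integral of $\lambda$ over this loop. The geodesic
part contributes at most $2r\sup|\lambda|$. The trajectories contribute on
average
$$\int_0^1\!\!\int_U\lambda(X_t)\,\om\,dt=
\int_0^1\!\!\int_U\lambda\wedge dH_{U,t}\,dt=M(H_U),$$
by the Stokes theorem. Thus $|E(H_U)-M(H_U)|\leq2r\sup|\lambda|$. Finally,
$e_H(x)$ differs from $e_{H_P}(x)+e_{H_N}(R_Px)$ by the area of a geodesic
triangle. Since $M(H_N)+M(H_P)=0$, the bound follows. \QED

The next lemma is the smooth computation mentioned in the Introduction (compare
\cite{KM1,KM2}), with a Hamiltonian error term added.

\begin{lemma}\label{smooth} Let $a_i,b_i\in\mathcal G$, $1\leq i\leq h$, be
diffeomorphisms. Suppose that $R=[a_1,b_1]\cdots[a_h,b_h]$ is the time one map
of a Hamiltonian $H$ with $M(H)=0$. Then
$$\Big|\sum_i\rho(a_i)\cdot\rho(b_i)\Big|\leq\frac{4h-1}{4(p-1)}+|E(H)|.$$
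\end{lemma}

{\bf Proof}. Let $B=B'\cup D$ be a closed surface of genus $h$, where $D$ is a
disc. Take the flat $\Sigma$--bundle over $B'$ with holonomy $a_i,b_i$. It
carries a closed 2--form $\Omega$ which restricts to $\om$ on the fibers and
whose kernel is the horizontal foliation. In particular $\Omega^2=0$ there. We
may assume that $H_t$ vanishes for $t$ near $0$ and $1$. Trivialize the bundle
near $\partial B'$ so that the leaves over $\partial B'$ are the trajectories
of $H$. Then $\Omega=\om+d(H_t\,dt)$ near the boundary. Extend it over
$D\times\Sigma$ as $\om+d(\chi(s)H_t\,dt)$, where $(s,t)$ are polar coordinates
and $\chi$ goes from $0$ near the center to $1$ near $\partial D$. The integrals
of $\Omega^2$ and of $\Omega\wedge\om$ over $D\times\Sigma$ are multiples of
$M(H)$, so both vanish.

The identity component of the diffeomorphism group of $\Sigma$ is contractible
\cite{EE}. So the trivialization over $D$ extends to all of $B$, and we can
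regard $\Omega$ as a closed form on $B\times\Sigma$ with $\int\Omega^2=0$. Write
$$[\Omega]=[\om]+k\,\sigma+\sum_i(\alpha_i\cup\varphi_i+\beta_i\cup\psi_i).$$
Here $\sigma$ is the orientation class of $B$, the classes $\alpha_i,\beta_i$
are dual to the standard generators, and $\varphi_i,\psi_i\in H^1(\Sigma,\R)$.
Up to a common sign $\varphi_i$ and $\psi_i$ are the fluxes of $a_i$ and $b_i$,
hence they are Poincar\'e dual to $\rho(a_i)$ and $\rho(b_i)$. The equation
$[\Omega]^2=0$ gives
$$\Big|\sum_i\rho(a_i)\cdot\rho(b_i)\Big|=|k|,\qquad\text{where}\quad
k=\int_{B\times\Sigma}\Omega\wedge\om=\int_{B'\times\Sigma}\Omega\wedge\om.$$

Cut $B'$ along the generators, based at a boundary point, to get a polygon with
$4h+1$ sides. The leaf over this polygon through $x\in\Sigma$ projects to
$\Sigma$ and lifts to a map of the polygon to $\Hy$. The last integral is the
mean over $x$ of the signed area of this map. Replace the images of the sides
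by geodesic segments. The resulting geodesic polygon splits into $4h-1$
triangles, so its area is at most $\frac{4h-1}{4(p-1)}$ in absolute value.

For a side lying over a generator, the replacement changes the area by
$\pm e(wx)$. Here $e$ is a function on $\Sigma$ depending only on the generator,
and $w$ is a word in the $a_i,b_i$, so it preserves area. Each generator occurs
twice, with opposite signs, and these changes cancel in the mean. For the side
lying over $\partial B'$ the mean change is $\pm E(H)$. \QED

We can now prove the inequality.

\begin{theorem}\label{MW} Let $\Sigma$ be a closed oriented surface of genus
$p\geq2$, and let $\mu$ be a probability measure on $\Sigma$ with full support
and without atoms. Let $h\geq1$ and let $f_i,g_i\in\Homeo_0(\Sigma)$ preserve
$\mu$ and satisfy $[f_1,g_1]\cdots[f_h,g_h]=\mathrm{id}$. Then
$$\Big|\sum_{i=1}^h\rho_\mu(f_i)\cdot\rho_\mu(g_i)\Big|\leq\frac{h-1}{p-1}.$$
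\end{theorem}

{\bf Proof}. By \cite{OU} an orientation-preserving homeomorphism carries $\mu$
to $\om$. So we may assume that $\mu$ is given by $\om$. Denote the sum by $S$.

By (A) we can approximate $f_i$ and $g_i$ by diffeomorphisms
$a_i=f_i\varepsilon_i$ and $b_i=g_i\varepsilon_i'$ in $\mathcal G$. Composing
them with time one maps of small symplectic vector fields, we arrange that
$\varepsilon_i,\varepsilon_i'\in\ker\rho$. Substitute these expressions in
$R=[a_1,b_1]\cdots[a_h,b_h]$ and move all the letters $f_i^{\pm1},g_i^{\pm1}$ to
the right, where their product is the identity. We get
$$R=\prod_{j=1}^{4h}w_j\,\eta_j\,w_j^{-1}.$$
The list $\eta_1,\dots,\eta_{4h}$ contains each of
$\varepsilon_i^{\pm1},\varepsilon_i'^{\,\pm1}$ exactly once. The $w_j$ are words
in the $f_i,g_i$, so they do not depend on the approximation.

Cover $\Sigma$ by the interiors of finitely many closed discs $\Delta$ with
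$\operatorname{diam}(w_j\Delta)\leq r/4$ for all $j$. By (B) each
$\varepsilon_i$ and each $\varepsilon_i'$ is a product of $m$ pieces with these
discs, and we use the inverse pieces for the inverse maps. Thus $R$ is a product
of $4hm$ pieces with discs of diameter at most $r/4$. By Lemma \ref{piece}
their values of $C$ cancel in pairs. The number $m$ and the maps $w_j$ are
fixed. So for a good enough approximation the norms of these pieces add up to
less than $r/4$. Lemmas \ref{local} and \ref{smooth} now give
\begin{equation}\label{rough}
|S|\leq\frac{4h-1}{4(p-1)}+K,
\end{equation}
where $K$ depends neither on $h$ nor on the $f_i,g_i$.

To remove the additive constants, view the relation as a homomorphism
$\pi_1B\to\mathcal G$, where $B$ has genus $h$. The pullback of the 2--cocycle
$(f,g)\mapsto\rho(f)\cdot\rho(g)$ takes the value $\pm2S$ on the fundamental
class of $B$. A connected $n$--fold cover of $B$ therefore gives a relation with
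$n(h-1)+1$ commutators and with sum $\pm nS$. Apply (\ref{rough}) to it, divide
by $n$ and let $n\to\infty$. \QED

\section{Consequences and examples}

Theorem \ref{comm} restricts the rotation vectors of any abelian group.

\begin{cor}\label{iso} If an abelian subgroup $A\subset\Homeo_0(\Sigma)$
preserves a probability measure $\mu$, then $\rho_\mu(A)$ spans an isotropic
subspace of $H_1(\Sigma,\R)$. In particular this subspace has dimension at most
$p$, and the mass flow homomorphism $\mathcal G\to H_1(\Sigma,\R)$ has no
homomorphic section.
\end{cor}

{\bf Proof}. The first claim is Theorem \ref{comm}. The image of a section would
be an abelian group whose rotation vectors fill $H_1(\Sigma,\R)$. \QED

\begin{ex}\rm The bound $p$ is attained. Twist flows supported in the $p$ annuli
of $N$ commute and preserve area. Their mass flows span the same subspace as
the components of $c$.
\end{ex}

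The version with two measures relates the speeds of $f$ and $g$ on different
parts of the surface.

\begin{cor} Let $f,g\in\Homeo_0(\Sigma)$ commute, and let $\mu,\nu$ be invariant
probability measures which are ergodic for the group they generate. If
$\rho_\mu(f)\cdot\rho_\nu(f)\neq0$, then there is one number $t$ such that
$\rho_\mu(g)=t\rho_\mu(f)$ and $\rho_\nu(g)=t\rho_\nu(f)$.
\end{cor}

{\bf Proof}. By ergodicity $\rho_x$ is almost everywhere constant for each of
the two measures. So Proposition \ref{track} gives $\rho_\mu(g)=t\rho_\mu(f)$ and
$\rho_\nu(g)=t'\rho_\nu(f)$. Theorem \ref{comm} shows that $t=t'$. \QED

For area-preserving maps, Theorem \ref{MW} measures how far two maps with
intersecting mass flows are from commuting.

\begin{cor} Let $f,g\in\mathcal G$. If $[f,g]$ is a product of $n$ commutators
$[u_j,v_j]$ with $u_j\in\ker\rho$ and $v_j\in\mathcal G$, then
$n\geq(p-1)\,|\rho(f)\cdot\rho(g)|$.
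\end{cor}

{\bf Proof}. Apply Theorem \ref{MW} with $h=n+1$. \QED

\begin{cor} The class of the cocycle $(f,g)\mapsto\rho(f)\cdot\rho(g)$ in the
cohomology $H^2(\mathcal G,\R)$ of the discrete group $\mathcal G$ is nonzero and
bounded. Hence it vanishes on every amenable subgroup.
\end{cor}

{\bf Proof}. An integral 2--cycle with $n$ simplices is represented by a map of
a closed surface whose components of genus $h\geq1$ satisfy $\sum(2h-2)\leq n/2$.
By Theorem \ref{MW} the value of the class on this cycle is at most a constant
times $n$. By scaling and density the class is bounded on real cycles in the
$\ell^1$ norm. The Hahn--Banach theorem then gives a bounded representative.
Real bounded cohomology of amenable groups vanishes in positive degrees
\cite{Gr}.

The class is nonzero already on diffeomorphisms, as is known from \cite{KM2}.
Indeed, take diffeomorphisms $a,b\in\mathcal G$ with $\rho(a)\cdot\rho(b)\neq0$.
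Their commutator is Hamiltonian, so by Banyaga's theorem \cite{Ba} it is a
product of commutators of Hamiltonian diffeomorphisms. This gives a relation on
which the class does not vanish. \QED

\end{document}
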